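\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage{geometry}

\newcommand{\BC}{{\mathbb C}}
\newcommand{\BE}{{\mathbb E}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\BR}{{\mathbb R}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\fch}{{\mathbf 1}}
\DeclareMathOperator{\Fav}{Fav}
\DeclareMathOperator{\Cp}{Cap}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Removable sets and integral geometry]{Removable sets for bounded analytic functions: nonexistence of integral-geometric criteria}
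\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Vitushkin conjectured that a compact planar set is removable for bounded analytic functions if and only if almost every line misses it. This is known to be false. We prove that it remains false when lines are replaced by any family of sets carrying a $\sigma$-finite measure, and also when finite configurations of points are tested. We further show that, at resolution $\delta$, the best approximation of analytic capacity by a hitting measure loses a factor $(\log(1/\delta))^{1-o(1)}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the problem}
Let $E$ be a compact subset of $\BC$. Its analytic capacity is $\gamma(E)=\sup|f'(\infty)|$, where $f$ ranges over the analytic functions on $\BC\setminus E$ with $|f|\le1$. By a theorem of Ahlfors \cite{A}, $E$ is removable for bounded analytic functions if and only if $\gamma(E)=0$. Painlev\'e's problem asks for a geometric description of such sets. Vitushkin \cite{Vi} proposed the answer
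\begin{equation}
\label{eq1.1}
\gamma(E)=0\quad\Longleftrightarrow\quad\Fav(E)=0,
\end{equation}
where the Favard length $\Fav(E)$ is the invariant measure of the set of lines meeting $E$.

For sets of finite length, \eqref{eq1.1} is true by the work of David \cite{D}. In general it is false. Mattila \cite{M1} showed that its right-hand side is not conformally invariant, and nonremovable sets of zero Favard length were constructed in \cite{JM,JyM}. Tolsa \cite{T1} later gave a criterion of a different kind: $\gamma(E)>0$ if and only if $E$ carries a nonzero measure of linear growth and finite curvature.

The counterexamples use the geometry of lines, so they leave open the possibility that lines are simply the wrong family. Conformal invariance is no obstacle in itself. For instance, Kakutani's theorem says that the removable sets for bounded harmonic functions are exactly the sets missed by almost every Brownian path. In the present paper we answer the following two questions.
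\begin{enumerate}[(a)]
\item Is there a family $(Z_\omega)$ of curves, or of any other sets, with a $\sigma$-finite measure $\sigma$ on the parameters, such that
\begin{equation}
\label{eq1.2}
T_Z(E):=\sigma\{\omega:Z_\omega\cap E\neq\emptyset\}
\end{equation}
vanishes exactly on the removable compact sets?
\item How closely can a functional of the form \eqref{eq1.2} approximate $\gamma$?
\end{enumerate}

\subsection{Definition of a test}
We call a family $Z=(Z_\omega)$ as above a \emph{random set}, and $T_Z$ its \emph{hitting measure}. Only measurability is required (see Definition \ref{def2.1}). In particular, no smoothness, transversality or invariance is assumed.

Since curvature is a function of three points, it is natural to admit criteria involving several points of $E$ at once. By a \emph{test} in $\BR^d$ we mean a sequence $(Z^k)_{k\ge1}$, where $Z^k$ is a random set in $(\BR^d)^k$. A compact set $E$ is \emph{negligible} for the test if
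\[
T_{Z^k}(E^k)=0,\quad k\ge1.
\]
This covers conditions on projections, visibility, sumsets and distance sets, and countable conjunctions of such conditions (see Example \ref{ex2.2}).

\subsection{Brief description of main results}
The answer to question (a) is negative.
\medskip\\
\textbf{Theorem 1} (cf. Theorem \ref{th3.6}). {\em If all compact sets of zero length are negligible for a test in $\BC$, then some compact set of positive analytic capacity is negligible for it. Hence no test characterizes the removable sets for bounded analytic functions. Likewise, no test in $\BR^d$, $d\ge2$, characterizes the sets of zero Lipschitz harmonic capacity.}

\medskip

Theorem 1 follows from an exact description of the pairs of Hausdorff measures that a test can separate.
\medskip\\
\textbf{Theorem 2} (cf. Theorem \ref{th3.4}). {\em Let $g,h$ be gauge functions such that $h(r)/r^t$ is nonincreasing for some $t\in(0,d)$. A test in $\BR^d$ satisfying
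\begin{equation}
\label{eq1.3}
\HH^g(E)=0\quad\Longrightarrow\quad E\text{ is negligible}\quad\Longrightarrow\quad\HH^h(E)=0
\end{equation}
for all compact $E$ exists if and only if $\int_0^1dh(r)/g(r)<\infty$.}

\medskip

For the proof we construct two random compact sets. The first has positive $\HH^h$-measure and the second has zero $\HH^g$-measure. Nevertheless, up to a constant, the second meets each fixed set at least as often as the first. Fubini's theorem then transfers negligibility from the second set to the first.

We now turn to question (b). Let $Q_0=[-4,4]^2$, and let $\DD_n$ be the family of nonempty unions of closed dyadic squares of side $2^{-n}$ contained in $Q_0$. Let $\Lambda_n$ be the infimum of the numbers $\Lambda$ for which some random set $Z$, possibly depending on $n$, satisfies
\begin{equation}
\label{eq1.4}
T_Z(E)\le\gamma(E)\le\Lambda\,T_Z(E),\quad E\in\DD_n.
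\end{equation}
\textbf{Theorem 3} (cf. Theorem \ref{th5.1}, Corollary \ref{cor5.2}). {\em There are absolute constants $c,C>0$ such that for all large $n$,}
\[
c\,\frac{n}{(\log n)^4}\le\Lambda_n\le Cn.
\]

The upper bound is classical. It is attained by fractal percolation, whose hitting measure is comparable to the Riesz capacity of order one. Thus, up to a power of $\log n$, no hitting measure approximates $\gamma$ better than a capacity which ignores the cancellation in the Cauchy kernel.

The lower bound needs a construction different from that in Theorem 2, because the $n$th generation of the usual one-dimensional Cantor set has analytic capacity only of order $n^{-1/2}$ (see \cite{T2}). We use the range of a L\'evy process whose drift turns slowly and randomly as the scale changes. This range lies on a short curve, so its analytic capacity is large. On the other hand, it points towards a fixed target at many scales, so it tends to hit the target either repeatedly or not at all.

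\subsection{Comments and related literature}
The closest earlier results are those of Jones and Murai \cite{JM} and Joyce and M\"orters \cite{JyM}, which give the first assertion of Theorem 1 for the family of lines. Peres and Solomyak \cite{PS} used percolation on trees to show that the expected Favard length of a random four-corner set decays like $1/n$. Chang, D\k{a}browski and Del Nin \cite{CDD} have recently studied the Favard length of non-homogeneous random Cantor sets and compared it with analytic capacity. Variants of Favard length for smooth families of curves and nonlinear projections are considered in \cite{BT,CDT,LMT}. We know of no earlier result on questions (a), (b) for arbitrary families.

Several of our tools are known. Testing a set by intersecting it with an independent random Cantor set goes back to Hawkes \cite{H}, and comparing random sets through their hitting probabilities is the intersection-equivalence of Peres \cite{P}. Lemmas \ref{lem3.1} and \ref{lem3.2} are versions of theorems of Lyons \cite{L}, and the ``if'' part of Theorem 2 is a standard consequence of the second. The curvature estimate in the proof of Theorem \ref{th3.6} is taken from Mattila \cite{M3}. Gradual rotation is the idea of the Venetian blind construction (see \cite{F,JyM}), and \eqref{eq4.5} is the first entrance decomposition from the potential theory of L\'evy processes \cite{PoS}. The new steps are Propositions \ref{prop3.3} and \ref{prop4.3}.

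We do not decide whether $\Fav(E)>0$ implies $\gamma(E)>0$ (see \cite{CT,T3} for this problem), and we do not claim that the power of $\log n$ in Theorem 3 is optimal.

\section{Capacities and random sets}

We write $B(x,r)$ for the open ball. The letters $c,C$ denote positive constants which may change from line to line.

\subsection{Hausdorff measures and capacities}
A \emph{gauge function} is a continuous strictly increasing $h:[0,1]\to[0,\infty)$ with $h(0)=0$. We denote by $\HH^h$ the corresponding Hausdorff measure, written $\HH^s$ when $h(r)=r^s$, and by $\HH^1_\infty$ the one-dimensional Hausdorff content. For Frostman's lemma and the mass distribution principle we refer to \cite{M2}. For compact $E\subset\BC$ we set
\[
\Cp_1(E)=\Big(\inf_\mu\iint|x-y|^{-1}\,\mu(dx)\,\mu(dy)\Big)^{-1},
\]
where $\mu$ ranges over the probability measures on $E$. We shall use the following known results.

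\begin{enumerate}
\item[(F1)] The capacity $\gamma$ is monotone, a closed disc of radius $r$ has capacity $r$, and $c\Cp_1(E)\le\gamma(E)\le C\HH^1_\infty(E)$ (see \cite{T2}).

\item[(F2)] (Melnikov \cite{Me}.) Let $R(x,y,z)$ be the radius of the circle through $x,y,z$. If $E$ carries a probability measure $\mu$ such that $\mu(B(x,r))\le Cr$ for all $x,r$, and $\iiint R^{-2}\,d\mu\,d\mu\,d\mu<\infty$, then $\gamma(E)>0$.

\item[(F3)] (Murai's inequality \cite{Mu}, in the form given in \cite[Chapter 4]{T2}.) If $\Sigma\subset\BC$ is a continuum of positive finite length and $F\subset\Sigma$ is compact, then
\[
\gamma(F)\ge c\,\HH^1_\infty(F)^{3/2}\,\HH^1(\Sigma)^{-1/2}.
\]

\item[(F4)] For an integer $0<s<d$ let $\gamma_{d,s}(E)=\sup|\langle S,1\rangle|$, where $S$ ranges over the real distributions supported in $E$ with $\|S*(x/|x|^{s+1})\|_\infty\le1$. For $s=d-1$ this is the Lipschitz harmonic capacity. If $\HH^s(E)=0$, then $\gamma_{d,s}(E)=0$. If $E$ carries a probability measure $\mu$ with
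\begin{equation}
\label{eq2.1}
\sup_x\int_0^\infty\Big(\frac{\mu(B(x,r))}{r^s}\Big)^2\,\frac{dr}{r}<\infty,
\end{equation}
then $\gamma_{d,s}(E)>0$. This follows from \cite[Theorem 4.6]{ENV} and the theorem of Volberg and Prat stated in \cite[Theorem 2.2]{CT}.

\item[(F5)] (See \cite{L,P}.) Let $Z$ be the limit set of dyadic fractal percolation in $Q_0$ with retention probability $1/2$. Then $c\Cp_1(E)\le\BP(Z\cap E\ne\emptyset)\le C\Cp_1(E)$ for all compact $E\subset Q_0$.
\end{enumerate}

\subsection{Random sets}

\begin{definition}
\label{def2.1}
Let $Y$ be a Polish space and $(\Omega,\FF,\sigma)$ be a complete $\sigma$-finite measure space. A family $(Z_\omega)_{\omega\in\Omega}$ of subsets of $Y$ is a \emph{random set} if its graph $\{(\omega,y):y\in Z_\omega\}$ is the projection of a set in $\FF\otimes\BB(Y)\otimes\BB(\BR)$.
\end{definition}

Each $Z_\omega$ is then analytic. By the measurable projection theorem \cite[Chapter III]{DM}, the set in \eqref{eq1.2} belongs to $\FF$ for Borel $E$. For the same reason, if $Z,Z'$ are random sets, then $\{(\omega,\omega'):Z_\omega\cap Z'_{\omega'}\neq\emptyset\}$ is measurable for the completed product measure, so Fubini's theorem applies to it. If $\Gamma$ is a random compact set on a probability space, then Choquet's capacitability theorem (see again \cite{DM}) gives, for analytic $A$,
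\begin{equation}
\label{eq2.2}
\BP(\Gamma\cap A\neq\emptyset)=\sup\{\BP(\Gamma\cap F\neq\emptyset):F\subset A,\ F\text{ compact}\}.
\end{equation}

\begin{example}
\label{ex2.2}
(i) The family of lines, every random closed set, and the range of every jointly measurable process are random sets.
\smallskip\\
(ii) Let $\Phi:\BR^l\times(\BR^d)^k\to\BR^j$ be Borel and $\tau$ be a $\sigma$-finite Borel measure on $\BR^l$. Set $Z_{(a,y)}=\{x:\Phi(a,x)=y\}$ and $\sigma=\tau\otimes dy$. Then
\[
T_Z(E^k)=\int|\Phi(a,E^k)|\,\tau(da),
\]
where $|\cdot|$ is the Lebesgue measure. In this way we obtain the mean size of linear or radial projections of $E$, the mean area of $E+aE$, and the length of the distance set of $E$.
\smallskip\\
(iii) A countable sum of hitting measures is a hitting measure: take the disjoint union of the parameter spaces.
\end{example}

\section{Nonexistence of integral-geometric criteria}

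\subsection{Two random subtrees}
\label{sub3.1}
Consider a rooted tree in which each vertex of level $n$ has $N_n<\infty$ children. We denote by $|v|$ the level of $v$, by $o$ the root, and by $[v]$ the set of infinite rays from $o$ passing through $v$. The space $[o]$ is compact in the usual topology. For a probability measure $\nu$ on $[o]$ we write $\nu(v)=\nu([v])$ and
\[
q_n(\nu)=\sum_{|v|=n}\nu(v)^2.
\]

Suppose that $N_n\ge2M$ for all $n$, where $M\ge2$ is an integer. Independently for each $v$, choose a set $S_v$ of $M$ children of $v$ uniformly at random. Let $\Gamma_v$ be the set of rays in $[v]$ which, from $v$ on, always pass to a chosen child, and let $\Gamma=\Gamma_o$. We set $P_n=\prod_{k<n}(M/N_k)$, so that $P_0=1$ and $P_{n+1}\le P_n/2$.

\begin{lemma}
\label{lem3.1}
Let $F\subset[o]$ be compact and $u:=\BP(\Gamma\cap F\neq\emptyset)>0$. Then $F$ carries a probability measure $\nu$ such that $\sum_nq_n(\nu)/P_n\le2M^2/u$.
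\end{lemma}
\begin{proof}
Set $u_v=\BP(\Gamma_v\cap F\neq\emptyset)$. Fix a vertex $v$ of level $n$ with $u_v>0$, and let $w$ range over its children. Write $p=M/N_n$, $s=\sum_wu_w$ and $t_w=u_w/s$. For distinct $w',w''\in S_v$ we have
\[
1-\prod_{w\in S_v}(1-u_w)\le\sum_{w\in S_v}u_w-u_{w'}u_{w''}.
\]
The left-hand side has mean $u_v$. Choosing the pair $(w',w'')$ uniformly in $S_v$ and taking expectations we get
\[
u_v\le ps-\frac{s^2(1-\sum_wt_w^2)}{N_n(N_n-1)}\le ps\Big(1-\frac{ps}{M^2}\Big(1-\sum_wt_w^2\Big)\Big).
\]
Since $1/(1-x)\ge1+x$ for $0\le x<1$, and $1/s=\sum_{u_w>0}t_w^2/u_w$, it follows that
\begin{equation}
\label{eq3.1}
\frac1{u_v}\ge\sum_{u_w>0}\frac{t_w^2}{pu_w}+\frac1{M^2}\Big(1-\sum_wt_w^2\Big).
\end{equation}
Define $\nu$ by $\nu(o)=1$ and $\nu(w)=t_w\nu(v)$. If $\nu(v)>0$, then $u_v>0$, so $[v]$ meets $F$. Hence $\nu$ is carried by $F$.

Write $q_n=q_n(\nu)$ and $I_n=\sum_{|v|=n,\,u_v>0}\nu(v)^2/(P_nu_v)$. Multiplying \eqref{eq3.1} by $\nu(v)^2/P_n$ and summing over $v$ gives $I_n\ge I_{n+1}+(q_n-q_{n+1})/(M^2P_n)$. Since $I_0=1/u$ and $I_l\ge q_l/P_l$, for every $l$ we have
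\[
\frac{M^2}{u}\ge\frac{q_l}{P_l}+\sum_{n<l}\frac{q_n-q_{n+1}}{P_n}
=q_0+\sum_{n=1}^lq_n\Big(\frac1{P_n}-\frac1{P_{n-1}}\Big)\ge\frac12\sum_{n=0}^l\frac{q_n}{P_n}.\qedhere
\]
\end{proof}

Let $(P'_n)_{n\ge0}$ be a nonincreasing sequence in $(0,1]$. Declare the root open with probability $P'_0$ and each vertex of level $n\ge1$ open with probability $P'_n/P'_{n-1}$, independently. A vertex \emph{survives} if it is open together with all its ancestors. We call this \emph{percolation with profile} $(P'_n)$, and denote by $\Gamma'$ the set of rays consisting of surviving vertices. The next lemma needs no condition on $(N_n)$.

\begin{lemma}
\label{lem3.2}
Let $\nu$ be a probability measure on a compact set $F\subset[o]$. With the convention $1/P'_{-1}=0$,
\[
\BP(\Gamma'\cap F\neq\emptyset)\ge\Big(\sum_{n\ge0}q_n(\nu)\Big(\frac1{P'_n}-\frac1{P'_{n-1}}\Big)\Big)^{-1}.
\]
\end{lemma}
\begin{proof}
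Let $V_l=\sum\nu(v)/P'_l$, the sum being over the surviving vertices of level $l$. Then $\BE V_l=1$. Two vertices of level $l$ whose last common ancestor has level $n$ both survive with probability $(P'_l)^2/P'_n$. Therefore
\[
\BE V_l^2=\sum_{n\le l}q_n(\nu)\Big(\frac1{P'_n}-\frac1{P'_{n-1}}\Big).
\]
By the Cauchy--Schwarz inequality, $\BP(V_l>0)\ge1/\BE V_l^2$. The events $\{V_l>0\}$ decrease, and on their intersection $\Gamma'$ meets $F$ by compactness.
\end{proof}

The energy in Lemma \ref{lem3.2} is linear in the reciprocal of the profile. We can therefore lower the profile drastically at rare random levels and keep the mean energy under control.

\begin{proposition}
\label{prop3.3}
Assume that $N_n\ge2M$ for all $n$, and let $g_n>0$ satisfy $\sum_nM^{-n}/g_n=\infty$. Then there exists a random subtree, with $D_n$ vertices of level $n$ and with set of rays $\Gamma'$, such that
\begin{enumerate}[\rm(i)]
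\item $\liminf_{n\to\infty}g_nD_n=0$ a.s.,
\item $\BP(\Gamma\cap A\neq\emptyset)\le6M^2\,\BP(\Gamma'\cap A\neq\emptyset)$ for every analytic $A\subset[o]$.
\end{enumerate}
\end{proposition}
\begin{proof}
Set $\theta_n=M^{-n}/g_n$ and $\Theta_n=\theta_0+\dots+\theta_n$. Let $\eta_0,\eta_1,\dots$ be independent, with $\eta_n=\Theta_n/\theta_n$ with probability $\theta_n/\Theta_n$, and $\eta_n=0$ otherwise. Define
\[
b_n=1+\sum_{k\le n}2^{k-n}\eta_k,\qquad P'_n=P_n/b_n.
\]
Since $\BE\eta_k=1$, we have $\BE b_n\le3$. Since $b_{n+1}\ge b_n/2$ and $P_{n+1}\le P_n/2$, the sequence $(P'_n)$ is nonincreasing. Given $\eta=(\eta_n)$, perform percolation with profile $(P'_n)$ and take the subtree of surviving vertices.

(i) We have $\Theta_n\to\infty$, so $\sum_n\theta_n/\Theta_n=\infty$ by the Abel--Dini theorem. By the Borel--Cantelli lemma, a.s. $\theta_nb_n\ge\Theta_n$ for infinitely many $n$. Moreover,
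\[
\BE(g_nD_n\,|\,\eta)=g_nM^n/b_n=1/(\theta_nb_n).
\]
The conditional Fatou lemma now yields (i).

(ii) By \eqref{eq2.2} we may assume that $A$ is compact and $u=\BP(\Gamma\cap A\ne\emptyset)>0$. Let $\nu$ be given by Lemma \ref{lem3.1}. By Lemma \ref{lem3.2} and Jensen's inequality,
\[
\BP(\Gamma'\cap A\neq\emptyset)\ge\BE\Big[\Big(\sum_n\frac{b_nq_n(\nu)}{P_n}\Big)^{-1}\Big]\ge\Big(3\sum_n\frac{q_n(\nu)}{P_n}\Big)^{-1}\ge\frac{u}{6M^2}.\qedhere
\]
\end{proof}

\subsection{Tests and Hausdorff measures}

\begin{theorem}
\label{th3.4}
Let $g,h$ be gauge functions such that $h(r)/r^t$ is nonincreasing for some $t\in(0,d)$.
\begin{enumerate}[\rm(i)]
\item Assume that $\int_0^1dh/g=\infty$ and that every compact $\HH^g$-null set is negligible for a test $(Z^k)$ in $\BR^d$. Then there is a negligible compact set $K$ with $0<\HH^h(K)<\infty$ which carries a probability measure $\mu$ such that
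\begin{equation}
\label{eq3.2}
\mu(B(x,r))\le Ch(r),\quad x\in\BR^d,\ 0<r<1.
\end{equation}
\item If $\int_0^1dh/g<\infty$, then \eqref{eq1.3} holds for some test with $Z^k=\emptyset$ for $k\ge2$.
\end{enumerate}
\end{theorem}
\begin{proof}
We may assume that $g(1)=h(1)=1$. Fix a closed cube $Q$ of diameter $1$. We prove (i) in two steps.
\\
{\em Step 1. Construction of $K$.} Choose an integer $M\ge2$ with $2^{-d}M^{d/t}\ge2M$. Let $r_n$ be the largest number of the form $2^{-j}$, $j\ge0$, with $h(r_n)\le M^{-n}$. Since $h(r/2)\ge2^{-t}h(r)$,
\begin{equation}
\label{eq3.3}
2^{-t}M^{-n}\le h(r_n)\le M^{-n}.
\end{equation}
Hence $(r_n/r_{n+1})^t\ge h(r_n)/h(r_{n+1})\ge2^{-t}M$, and so $N_n:=(r_n/r_{n+1})^d\ge2M$. The closed dyadic subcubes of $Q$ of diameter $r_n$ form level $n$ of a tree as in Section \ref{sub3.1}. Let $\pi:[o]\to Q$ be the continuous map sending a ray to the common point of its cubes.

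Set $K=\pi(\Gamma)$, and let $\mu$ be the image under $\pi$ of the uniform measure on $\Gamma$. If $r_{n+1}\le r<r_n$, then $B(x,r)$ meets boundedly many cubes of level $n$, so $\mu(B(x,r))\le CM^{-n}\le Ch(r)$ by \eqref{eq3.3}. This proves \eqref{eq3.2}, and hence $\HH^h(K)>0$. Also, $\HH^h(K)\le\liminf_n M^nh(r_n)\le1$. Finally, the integral of $dh/g$ over $[r_{n+1},r_n]$ is at most $M^{-n}/g(r_{n+1})$, so
\begin{equation}
\label{eq3.4}
\sum_nM^{-n}/g(r_n)=\infty.
\end{equation}
{\em Step 2. The set $K$ is a.s. negligible.} Fix $k\ge j\ge1$, a surjection $\iota:\{1,\dots,k\}\to\{1,\dots,j\}$, and distinct vertices $v_1,\dots,v_j$ of a common level. Consider the analytic sets
\[
A_\omega=\{(\xi_1,\dots,\xi_j)\in[v_1]\times\dots\times[v_j]:(\pi\xi_{\iota(1)},\dots,\pi\xi_{\iota(k)})\in Z^k_\omega\}.
\]
Finitely many distinct rays have distinct vertices at some level. Therefore, if $K^k$ meets $Z^k_\omega$, then $\prod_i\Gamma_{v_i}$ meets $A_\omega$ for one of the countably many choices of $j,\iota,v_1,\dots,v_j$. It is thus enough to prove, for each choice, that
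\begin{equation}
\label{eq3.5}
\sigma\Big\{\omega:A_\omega\cap\prod_i\Gamma_{v_i}\neq\emptyset\Big\}=0\quad\text{a.s.}
\end{equation}

The sets $\Gamma_{v_i}$ are independent. By \eqref{eq3.4}, Proposition \ref{prop3.3} applies to the tree of descendants of each $v_i$, with $g_n=g(r_{|v_i|+n})$. It provides random compact sets $\Gamma'_i\subset[v_i]$, which we take independent of each other and of the $\Gamma_{v_i}$. By part (i) of that proposition, the compact set $\bigcup_i\pi(\Gamma'_i)$ is a.s. $\HH^g$-null, and hence negligible. By Fubini's theorem,
\begin{equation}
\label{eq3.6}
\BP\Big(A_\omega\cap\prod_i\Gamma'_i\neq\emptyset\Big)=0\quad\text{for $\sigma$-a.e. }\omega.
\end{equation}
If all factors but one in a product of compact sets are fixed, then the product meets $A_\omega$ exactly when the remaining factor meets a certain analytic set. Hence we may use Proposition \ref{prop3.3}(ii) to replace the factors one at a time, which gives
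\[
\BP\Big(A_\omega\cap\prod_i\Gamma_{v_i}\neq\emptyset\Big)\le(6M^2)^j\,\BP\Big(A_\omega\cap\prod_i\Gamma'_i\neq\emptyset\Big).
\]
Together with \eqref{eq3.6} and Fubini's theorem this yields \eqref{eq3.5} and completes the proof of (i).

(ii) Write $g_n=g(2^{-n})$, $h_n=h(2^{-n})$ and $1/g_{-1}=0$. On the tree of all dyadic subcubes of $Q$ perform percolation with profile $(g_n)$, and set $Z=\pi(\Gamma')$. A set of diameter $r\in[2^{-n},2^{-n+1})$ meets boundedly many cubes of level $n$, so $Z$ hits it with probability at most $Cg(r)$. Hence $T_Z$ vanishes on compact $\HH^g$-null sets.

Let $E\subset Q$ be compact with $\HH^h(E)>0$. Lifting a Frostman measure of $E$ we get a probability measure $\nu$ on $\pi^{-1}(E)$ with $\nu(v)\le Ch_{|v|}$. Thus $q_n(\nu)\le Ch_n$. Since
\[
\sum_{n\ge0}h_n\Big(\frac1{g_n}-\frac1{g_{n-1}}\Big)=\sum_{n\ge0}\frac{h_n-h_{n+1}}{g_n}\le\int_0^1\frac{dh}{g}<\infty,
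\]
Lemma \ref{lem3.2} gives $T_Z(E)>0$. It remains to cover $\BR^d$ by countably many translates of $Q$ and use Example \ref{ex2.2}(iii).
\end{proof}

\begin{remark}
Taking $g(r)=h(r)=r^s$ with $0<s<d$, we see that no test characterizes the compact $\HH^s$-null sets. Hitting probabilities of random fields are often bounded below by a capacity and above by a Hausdorff measure (see, e.g., \cite{DKN}). In this range of $s$, the second bound can never give the exact polarity criterion.
\end{remark}

\subsection{Removable sets}

\begin{theorem}
\label{th3.6}
Let $0<s<d$ be integers. If every compact $\HH^s$-null set is negligible for a test in $\BR^d$, then there is a negligible compact set $K$ with $\gamma_{d,s}(K)>0$. If $d=2$, then also $\gamma(K)>0$. Consequently, no test has exactly the null sets of $\gamma$, or of $\gamma_{d,s}$, as its negligible compact sets.
\end{theorem}
\begin{proof}
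Let $g(r)=r^s$ and $h(r)=r^s/\log(e^2/r)$. Then $s\le rh'(r)/h(r)\le s+1/2<d$ on $(0,1]$, and
\[
\int_0^1\frac{dh}{g}\ge s\int_0^1\frac{dr}{r\log(e^2/r)}=\infty,\qquad\int_0^1\Big(\frac{h(r)}{r^s}\Big)^2\frac{dr}{r}<\infty.
\]
Let $K,\mu$ be given by Theorem \ref{th3.4}(i). By \eqref{eq3.2}, $\mu$ satisfies \eqref{eq2.1}, so $\gamma_{d,s}(K)>0$ by (F4). If $d=2$, then $s=1$ and $\mu$ has linear growth. Since $2R(x,y,z)\ge\max\{|x-y|,|x-z|\}$, we have
\[
\iint R(x,y,z)^{-2}\,\mu(dy)\,\mu(dz)\le8\int_0^\infty\frac{\mu(B(x,r))^2}{r^3}\,dr\le C.
\]
Hence $\gamma(K)>0$ by (F2). The last assertion follows because, by (F1) and (F4), the capacities in question vanish on compact $\HH^s$-null sets.
\end{proof}

\section{L\'evy processes with rotating drift}
\label{sec4}

In this section $n$ is a large integer and
\[
\delta=2^{-n},\qquad m=\lfloor n/(\kappa\log^3n)\rfloor,\qquad\beta=1/m.
\]
Here $\kappa\ge1$ is an absolute constant which will be fixed in the proof of Proposition \ref{prop4.3}. The constants in that proof and in Lemmas \ref{lem4.1} and \ref{lemA.1} do not depend on $\kappa$, provided $n$ is large enough in terms of $\kappa$. Note that $\kappa\log^3n\le n\beta\le2\kappa\log^3n$.

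\subsection{Construction and basic estimates}
Let $\varphi_0,\varphi_1,\dots$ be independent and uniform on $\BR/2\pi\mathbb Z$, and let $\psi_l\in[0,2\pi)$ represent $\varphi_{l+1}-\varphi_l$. We define angles and unit vectors by
\begin{equation}
\label{eq4.1}
\alpha_{lm+j}=\varphi_l+j\psi_l/m\quad(l\ge0,\ 0\le j<m),\qquad e_k=\exp(i\alpha_k).
\end{equation}
Then $|e_k-e_{k-1}|\le2\pi\beta$. We write $\BP_\alpha,\BE_\alpha$ for conditioning on $\alpha=(\alpha_k)$.

Given $\alpha$, let $Y^1,\dots,Y^n$ be independent compound Poisson processes in $\BC$. The process $Y^k$ jumps at rate $2^k$, and its jumps are distributed as
\[
2^{-k}(e_{k-1}-e_k+\beta\zeta),
\]
where $\zeta$ is a standard Gaussian vector in the plane. Set $X_t=te_n+\sum_{k=1}^nY^k_t$. Since $\BE_\alpha Y^k_t=t(e_{k-1}-e_k)$, for each $0\le k\le n$ we have
\begin{equation}
\label{eq4.2}
X_t=te_k+W^k_t+\sum_{j\le k}Y^j_t,\qquad W^k_t:=\sum_{j>k}(Y^j_t-\BE_\alpha Y^j_t).
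\end{equation}
Here $W^k$ is a martingale, $W^n=0$ and
\begin{equation}
\label{eq4.3}
\BE_\alpha|W^k_t|^2\le C\beta^2t\,2^{-k}.
\end{equation}

\begin{lemma}
\label{lem4.1}
For every $\alpha$ the following statements hold.
\begin{enumerate}[\rm(i)]
\item If $1\le k\le n$ and $2^{-k-1}\le t\le2^{-k}$, then the law of $X_t$ dominates $c\beta^{-2}4^k$ times the Lebesgue measure on $B(te_k,3\beta2^{-k})$.
\item For each $t\in(0,1]$ there is a unit vector $e$ with $\BP_\alpha(|X_t-te|>t/4)\le C\beta$.
\item $\int_0^1\BP_\alpha(|X_t|\le r)\,dt\le Cr$ for $r\ge\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Consider the event that on $[0,t]$ the processes $Y^j$, $j<k$, do not jump, $Y^k$ jumps exactly once, and $|W^k_t|\le C\beta2^{-k}$. By \eqref{eq4.3} and independence, its probability is at least $c$. Conditionally on this event, $X_t=te_k+\beta2^{-k}(\zeta+V)$, where $\zeta$ is standard Gaussian, $V$ is independent of $\zeta$ and $|V|\le C$. This proves (i).

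(ii) Let $k$ be the largest index in $\{1,\dots,n\}$ with $\beta2^{-k}\ge t$, and let $k=0$ if there is none. The probability that some $Y^j$ with $j\le k$ jumps on $[0,t]$ is at most $2\beta$. Either $k=n$ or $\beta2^{-k}<2t$, and in both cases $\BE_\alpha|W^k_t|^2\le C\beta t^2$. By \eqref{eq4.2} and Chebyshev's inequality, (ii) holds with $e=e_k$.

(iii) Let $t\le1$, and let $j_*$ be the least $j$ such that $Y^j$ jumps on $[0,t]$. Then $\BP_\alpha(j_*=j)\le\exp(-t2^{j-1})$ for $j\ge2$. Conditionally on $j_*=j$, the variable $X_t$ has an independent summand $\beta2^{-j}\zeta$, so its density is at most $\beta^{-2}4^j$. The probability that there is no jump at all is at most $e^{-t/\delta}$. Summing over $j$ we get
\begin{equation}
\label{eq4.4}
\sup_y\BP_\alpha(|X_t-y|\le r)\le C\min\Big\{1,\frac{r^2}{\beta^2t^2}\Big\}+e^{-t/\delta}.
\end{equation}
Now let $4r\le t\le1$. Write $X_t$ as the sum of two independent copies of $X_{t/2}$, and let $e$ be the vector given by (ii) for $t/2$. If $|X_t|\le r$, then one of the copies is at distance greater than $t/8$ from $te/2$. Applying (ii) to this copy and \eqref{eq4.4} to the other gives
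\[
\BP_\alpha(|X_t|\le r)\le C\beta\min\Big\{1,\frac{r^2}{\beta^2t^2}\Big\}+Ce^{-t/(2\delta)}.
\]
The integral of the right-hand side over $t>0$ is at most $C(r+\delta)$. The times $t<4r$ contribute at most $4r$, which proves (iii).
\end{proof}

\subsection{Analytic capacity of the range}
Let $w$ be uniform on $[0,1]^2$ and independent of $(\alpha,X)$. We denote by $\mathcal R$ the union of the closed dyadic squares of side $\delta$ in $Q_0$ which meet $w+X([0,1])$.

\begin{proposition}
\label{prop4.2}
For large $n$ we have $\BP(\gamma(\mathcal R)\ge c(\log n)^{-3})\ge3/4$.
\end{proposition}
\begin{proof}
We condition on $\alpha$ and $w$.
\\
{\em Step 1. Growth of the occupation measure.} Fix $s\in[0,1]$ and $r\ge\delta$, and let $O$ be the Lebesgue measure of $\{t\in[s,1]:|X_t-X_s|\le r\}$. If $s<t_1<\dots<t_p$ belong to this set, then the successive increments of $X$ have modulus at most $2r$. These increments are independent, so Lemma \ref{lem4.1}(iii) gives $\BE_\alpha O^p\le p!(Cr)^p$. Hence $\BP_\alpha(O>\lambda r)\le2e^{-c\lambda}$ for $\lambda>0$. The same argument applies to the times in $[0,s]$.

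Take $\lambda=C\log n$ with $C$ large. Call $s$ \emph{good} if
\[
|\{t\in[0,1]:|X_t-X_s|\le2^{-k}\}|\le2\lambda2^{-k},\quad0\le k\le n.
\]
Each $s$ is good with probability at least $1-1/n$. Therefore, with probability at least $1-2/n$, the set of good times has measure at least $1/2$. Let $\mu_0$ be the image of the Lebesgue measure on this set under $s\mapsto w+X_s$. Any disc of positive $\mu_0$-measure contains the image of a good time, so
\[
\mu_0(B(x,r))\le C\lambda r,\quad x\in\BC,\ r\ge\delta.
\]
{\em Step 2. A short curve.} Filling in the jumps of $w+X$ on $[0,1]$ by segments we obtain a polygonal curve. Its length $\mathcal L$ satisfies $\mathcal L\ge1$ and $\BE_\alpha\mathcal L\le1+Cn\beta\le C\log^3n$. By \eqref{eq4.2}, \eqref{eq4.3} with $k=0$ and Doob's inequality, $\BP_\alpha(\sup_{t\le1}|X_t|>2)\le C\beta^2$. Thus, with probability at least $3/4$,
\[
\mu_0(\BC)\ge1/2,\qquad\mathcal L\le C\log^3n,\qquad w+X([0,1])\subset[-2,3]^2.
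\]
We work on this event. The curve meets at most $C\mathcal L/\delta$ closed dyadic squares of side $\delta$. The union $\Sigma$ of their boundaries is a continuum with $\HH^1(\Sigma)\le C\log^3n$.

Spread the $\mu_0$-mass of each half-open dyadic square of side $\delta$ uniformly over its lower side. The resulting measure $\mu_1$ is carried by $\Sigma\cap\mathcal R$ and satisfies $\mu_1(B(x,r))\le C\lambda r$ for all $r>0$. Hence $\HH^1_\infty(\Sigma\cap\mathcal R)\ge c/\log n$. By (F3),
\[
\gamma(\mathcal R)\ge\gamma(\Sigma\cap\mathcal R)\ge c(\log n)^{-3/2}(\log n)^{-3/2}.\qedhere
\]
\end{proof}

\subsection{Hitting probabilities of the range}
For $H\subset Q_0$ let $\mathcal N_k(H)$ be the number of closed dyadic squares of side $2^{-k}$ in $Q_0$ which meet $H$, and let
\[
L(H)=2^{-n}\mathcal N_n(H)+\frac1n\sum_{k=0}^n2^{-k}\mathcal N_k(H).
\]

\begin{proposition}
\label{prop4.3}
If $\kappa$ is a sufficiently large absolute constant and $n$ is large, then for every $H\subset Q_0$,
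\[
\BP(\mathcal R\cap H\neq\emptyset)\le C\,L(H)\,\frac{\log n}{n}.
\]
\end{proposition}
\begin{proof}
We may assume that $H\neq\emptyset$. Write $L=L(H)$, and let $A$ be the closed $2\delta$-neighborhood of $H$. For $z\in\BC$ let $\tau_z=\inf\{t\ge0:z+X_t\in A\}$. Define measures on $A$ by
\[
\nu_\alpha(\cdot)=\int_\BC\BP_\alpha(\tau_z\le1,\ z+X_{\tau_z}\in\cdot)\,dz,\qquad\nu=\BE\nu_\alpha,
\]
and set $u=\nu(A)$. If $\mathcal R$ meets $H$, then $\tau_w\le1$, so $\BP(\mathcal R\cap H\ne\emptyset)\le u$. It is therefore enough to show that $u\le CL(\log n)/n$, and we may assume that $u\ge L(\log n)/n$.
\\
{\em Step 1. The first entrance inequality.} Let $f\ge0$ be Borel. By translation invariance and the strong Markov property at $\tau_z$,
\begin{equation}
\label{eq4.5}
2\int_\BC f(z)\,dz=\int_\BC\BE_\alpha\int_0^2f(z+X_t)\,dt\,dz\ge\int_A\BE_\alpha\int_0^1f(x+X_t)\,dt\,\nu_\alpha(dx).
\end{equation}
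By Lemma \ref{lem4.1}(ii), $\BP_\alpha(|X_t|\le2t)\ge1/2$ for $t\le1$ and large $n$. Taking $f=\fch_{B(y,3r)}$ in \eqref{eq4.5} and keeping only the times $t\le r$, we obtain
\begin{equation}
\label{eq4.6}
\nu_\alpha(B(y,r))\le C_1r,\quad y\in\BC,\ 0<r\le1,
\end{equation}
with $C_1=36\pi$. The same bound holds for $\nu$. In particular $u<\infty$.

Let $\Delta_k$ be the open $2\beta2^{-k}$-neighborhood of the segment $[2^{-k-1},2^{-k}]e_k$. For $z\in\Delta_k$, the times $t\in[2^{-k-1},2^{-k}]$ with $|z-te_k|<3\beta2^{-k}$ form a set of measure at least $\beta2^{-k}$. By Lemma \ref{lem4.1}(i), the measure $\int_0^1\BP_\alpha(X_t\in\cdot)\,dt$ therefore dominates $G_\alpha(z)\,dz$, where
\[
G_\alpha=c\sum_{k=1}^n\beta^{-1}2^k\fch_{\Delta_k}.
\]
By \eqref{eq4.5}, $\int G_\alpha(y-x)\,\nu_\alpha(dx)\le2$ for a.e. $y$. The left-hand side is lower semicontinuous, so this holds for every $y$. Integrating with respect to the nonrandom measure $\nu$ gives
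\begin{equation}
\label{eq4.7}
\int U_\alpha\,d\nu_\alpha\le2u,\qquad U_\alpha(x):=\int G_\alpha(y-x)\,\nu(dy).
\end{equation}
{\em Step 2. Many annuli carry mass.} Set $a=c_0u/L$, where $c_0$ is a small absolute constant. For large $n$ we have $a\ge1/n$. Call $k\in\{1,\dots,\lfloor n/2\rfloor\}$ \emph{heavy} for $x$ if $\nu(B(x,2^{-k}))\ge a2^{-k}$.

The set $A$ is covered by $C\mathcal N_k(H)$ squares of diameter less than $2^{-k}$. Hence the points for which $k$ is not heavy have $\nu$-measure at most $Ca2^{-k}\mathcal N_k(H)$. The sum of these bounds over $k$ is at most $CanL$, which does not exceed $nu/16$ if $c_0$ is small. By Markov's inequality, the set $A_0$ of points of $A$ with at least $n/4$ heavy indices satisfies $\nu(A_0)\ge u/2$.

Let $O_j(x)=B(x,2^{-j})\setminus B(x,2^{-j-1})$, and let $J(x)$ be the set of $j\in[1,3n/4]$ with
\[
\nu(O_j(x))\ge a2^{-j}/4.
\]
Set $\ell=\lceil\log_2(2C_1n)\rceil$. By \eqref{eq4.6}, $\nu(B(x,2^{-k-\ell}))\le a2^{-k}/2$. If $k$ is heavy for $x$, then the annuli $O_j(x)$ with $k\le j<k+\ell$ have total mass at least $a2^{-k}/2$, so one of these $j$ belongs to $J(x)$. Consequently,
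\begin{equation}
\label{eq4.8}
\#J(x)\ge n/(4\ell)\ge cn/\log n,\quad x\in A_0.
\end{equation}
{\em Step 3. A lower bound for $U_\alpha$.} Let $\mathcal Q$ be the family of half-open dyadic squares of side $\delta$ meeting $A_0$. Then $\#\mathcal Q\le C\mathcal N_n(H)$. Fix $Q\in\mathcal Q$ and a point $x_Q\in Q\cap A_0$, and write $J=J(x_Q)$. For $j\in J$ and an angle $\varphi$, let $F_j(\varphi)$ be the proportion of the $\nu$-mass of $O_j(x_Q)$ carried by the points $y$ for which $\arg(y-x_Q)$ is within $\beta$ of $\varphi$. The functions $F_j$ are nonrandom, take values in $[0,1]$ and have mean $\beta/\pi$ over the circle.

Let $x\in Q$ and $j\in J$. Since $j\le3n/4$, we have $|x-x_Q|<\beta2^{-j}$ for large $n$. Hence every $y$ counted in $F_j(\alpha_j)$ satisfies $y-x\in\Delta_j$, and
\[
U_\alpha(x)\ge ca\beta^{-1}\sum_{j\in J}F_j(\alpha_j),\quad x\in Q.
\]
Let $\mathcal G_Q$ be the event that the last sum is at least $\beta\,\#J/(4\pi)$. By \eqref{eq4.8}, on $\mathcal G_Q$ we have $U_\alpha\ge can/\log n$ throughout $Q$. By Lemma \ref{lemA.1} and \eqref{eq4.8},
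\[
\BP(\mathcal G_Q^c)\le\exp(-c\beta n/\log^2n)\le\exp(-c\kappa\log n).
\]
We fix $\kappa$ so that the right-hand side is at most $1/n$.
\\
{\em Step 4. Conclusion.} By \eqref{eq4.6}, $\nu_\alpha(Q)\le C_1\delta$ for every $\alpha$. Therefore, for large $n$,
\[
\BE\sum_{Q\in\mathcal Q}\nu_\alpha(Q)\fch_{\mathcal G_Q}\ge\nu(A_0)-\frac{C\delta\,\mathcal N_n(H)}{n}\ge\frac u2-\frac{CL}{n}\ge\frac u4.
\]
Taking expectations in \eqref{eq4.7} we get $2u\ge c\,u\,an/\log n$. Thus $a\le C(\log n)/n$, which is the required bound on $u$.
\end{proof}

\section{Approximation of analytic capacity by hitting measures}

\begin{theorem}
\label{th5.1}
There are absolute constants $c,C,n_0$ with the following property. Let $n\ge n_0$, and let $Z$ be a random set in $\BC$ such that $T_Z(Q)\le2^{-k}$ for every closed dyadic square $Q\subset Q_0$ of side $2^{-k}$, $0\le k\le n$. Then there exists $E\in\DD_n$ with
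\[
\gamma(E)\ge\frac{c}{(\log n)^3},\qquad T_Z(E)\le C\,\frac{\log n}{n}.
\]
\end{theorem}
\begin{proof}
There are $64\cdot4^k$ dyadic squares of side $2^{-k}$ in $Q_0$, so $\int\mathcal N_k(Z_\omega\cap Q_0)\,\sigma(d\omega)\le64\cdot2^k$. By Fubini's theorem and Proposition \ref{prop4.3},
\[
\BE\,T_Z(\mathcal R)=\int\BP(\mathcal R\cap Z_\omega\neq\emptyset)\,\sigma(d\omega)\le C\,\frac{\log n}{n}\int L(Z_\omega\cap Q_0)\,\sigma(d\omega)\le C\,\frac{\log n}{n}.
\]
By Markov's inequality, $T_Z(\mathcal R)\le C(\log n)/n$ with probability at least $1/2$. By Proposition \ref{prop4.2}, some realization $E$ of $\mathcal R$ satisfies both estimates.
\end{proof}

\begin{corollary}
\label{cor5.2}
For large $n$ we have $cn(\log n)^{-4}\le\Lambda_n\le Cn$.
\end{corollary}
\begin{proof}
By (F1), the analytic capacity of a square is at most its side. Hence any $Z$ satisfying \eqref{eq1.4} meets the assumption of Theorem \ref{th5.1}, and the lower bound follows.

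For the upper bound, let $E\in\DD_n$. By Frostman's lemma, $E$ carries a measure $\mu$ with $\mu(B(x,r))\le r$ and $\mu(E)\ge c\HH^1_\infty(E)$. After spreading the mass uniformly within the squares forming $E$, we have $\mu(B(x,r))\le C\min\{r,2^nr^2\}$. It follows that $\int|x-y|^{-1}\mu(dy)\le Cn$ for all $x$. By this and (F1),
\[
c\Cp_1(E)\le\gamma(E)\le C\HH^1_\infty(E)\le Cn\Cp_1(E).
\]
Thus the random set of (F5), with its law multiplied by a suitable absolute constant, satisfies \eqref{eq1.4} with $\Lambda=Cn$.
\end{proof}

\appendix

\section{A concentration estimate for the directions}

We keep the notation of Section \ref{sec4}.

\begin{lemma}
\label{lemA.1}
Let $J\subset\{1,\dots,n\}$ be nonempty. For $j\in J$ let $F_j:\BR/2\pi\mathbb Z\to[0,1]$ be a Borel function with mean $\beta/\pi$. Then
\[
\BP\Big(\sum_{j\in J}F_j(\alpha_j)<\frac{\beta\,\#J}{4\pi}\Big)\le\exp\Big(-\frac{c\beta\,\#J}{\log n}\Big).
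\]
\end{lemma}
\begin{proof}
Let $J_l=J\cap[lm,(l+1)m)$ and $V_l=\sum_{j\in J_l}F_j(\alpha_j)$. The variables $\varphi_l,\psi_l$ in \eqref{eq4.1} are independent and uniform. Hence, for $j<j'$ in $J_l$, the angle $\alpha_j$ is uniform, and $\alpha_{j'}-\alpha_j$ is independent of it and uniform on an arc of length $2\pi(j'-j)/m$. So the density of $(\alpha_j,\alpha_{j'})$ with respect to the uniform probability on the torus is at most $m/(j'-j)$. Since $m\beta=1$ and $F_j^2\le F_j$,
\[
\BE V_l^2\le\sum_{j\in J_l}\Big(\frac\beta\pi+\sum_{j'\in J_l\setminus\{j\}}\frac{\beta^2m}{\pi^2|j-j'|}\Big)\le C\beta\,\#J_l\,\log n.
\]
Choose a parity such that the sets $J_l$ with $l$ of this parity contain at least half of $J$. Let $V=\sum V_l$ and $S=\sum\BE V_l^2$, the sums being over these $l$. Then $\BE V\ge\beta\,\#J/(2\pi)$ and $S\le C\beta\,\#J\log n$.

The summands of $V$ are independent, because $V_l$ is a function of $(\varphi_l,\varphi_{l+1})$. Since $e^{-x}\le1-x+x^2/2$ for $x\ge0$, we have $\BE e^{-\lambda V}\le\exp(-\lambda\BE V+\lambda^2S/2)$ for $\lambda>0$. Taking $\lambda=\BE V/(2S)$ and applying Markov's inequality yields
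\[
\BP(V\le\BE V/2)\le\exp\big(-(\BE V)^2/(8S)\big),
\]
and the lemma follows.
\end{proof}

\end{document}
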